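\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corA}[theoremA]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\dist}{dist}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\En}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\sE}{\mathsf E}
\newcommand{\sW}{\mathsf W}
\newcommand{\bv}{\mathbf v}
\newcommand{\ii}{^{-1}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title[Flexible stability of $\Aut(F_n)$]{Automorphism groups of free groups of large rank are flexibly stable in permutations}
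\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $\Aut(F_n)$ is flexibly stable in permutations, with a linear rate, for all sufficiently large $n$. The same follows for $\Out(F_n)$.
\end{abstract}

\maketitle

\section{Introduction}

A finitely presented group is \emph{flexibly P-stable} if permutations of a finite set that satisfy its relations at nearly all points can be turned into an action by adding few points and changing few values. It is \emph{P-stable} if no points have to be added. The rate is \emph{linear} if the number of changes is at most a constant times the number of violated relations (see \S\ref{sec:almost}). We prove:

\begin{theoremA}\label{thm:main}
For all sufficiently large $n$ the group $\Aut(F_n)$ is flexibly P-stable with a linear rate.
\end{theoremA}

Adding points cannot be avoided: Becker and Lubotzky, who introduced the flexible notion, showed that $\Aut(F_n)$ and $\Out(F_n)$ are not P-stable for $n\ge3$ \cite{BL}.

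Among non-amenable groups, virtually free groups are P-stable with a linear rate \cite{LL} and surface groups are flexibly P-stable \cite{LLM}, whereas $F_2\times\bbZ$ is not flexibly P-stable \cite{Ioana}. The closest earlier result is Thom's recent theorem that $\mathrm{SL}_d(\bbZ)$ for $d\ge6$ and $\mathrm{Sp}_{2g}(\bbZ)$ for $g\ge5$ are flexibly P-stable \cite{Thom}. His proof relies on the Stuck--Zimmer theorem and on bounded generation, and it produces actions of congruence quotients. These tools are not available for $\Aut(F_n)$. This group is not linear, is not boundedly generated, and its finite actions are not classified.

Flexible stability passes to quotients by finitely generated normal subgroups, which gives:

\begin{corA}\label{cor:quot}
For all sufficiently large $n$, every quotient of $\Aut(F_n)$ by a finitely generated normal subgroup is flexibly P-stable with a linear rate. This includes $\Out(F_n)$ and $\mathrm{GL}_n(\bbZ)$.
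\end{corA}

The proof does not give an explicit bound on the rank.

\subsection*{Halving the defect}
We obtain Theorem \ref{thm:main} by repeating a single step, as in the defect diminishing method of \cite{DGLT}. Below, $B(X)$ is the set of points of an almost action $X$ at which some relation fails.

\begin{theorem}\label{thm:halve}
Let $n$ be sufficiently large. For every almost action $X$ of $\Aut(F_n)$ there is an almost action $X'$ with $|B(X')|\le\frac12|B(X)|$ and $\dist(X,X')\le e^n|B(X)|$.
\end{theorem}

The idea is to cut out a region around $B(X)$ and rebuild it from outside. A missing point is recorded by its images under random elements of several commuting subgroups with large orbits. The main tasks are to find such subgroups and to keep enough of them while moving around in $\Aut(F_n)$.

Several ingredients have precedents. Recovering points from random translates is the method of Becker and Chapman \cite{BC}. Kazhdan subgroups are used to control what commutes with them in \cite{KT,Thom}. Proposition \ref{prop:pieces} is a version of Kun's expander decomposition \cite{Kun} with a linear bound. Proposition \ref{prop:contract} is an analogue of relative property (T) for $\bbZ^d\rtimes\mathrm{SL}_d(\bbZ)$. For a different use of large rank, to prove property (T), see \cite{FSS}.

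\section{Almost actions of \texorpdfstring{$\Aut(F_n)$}{Aut(Fn)}}\label{sec:almost}

We regard $G=\Aut(F_n)$ as the group of moves on ordered bases of $F_n$, composed from left to right. The $n$ slots of a basis are called \emph{letters}. Let $S$ consist of the transvections $x\mapsto xy^{\pm1}$ and $x\mapsto y^{\pm1}x$, the inversions and the transpositions. The \emph{support} of a word is the set of letters named in it. For a set of letters $J$, the generators supported in $J$ generate a subgroup $G_J\cong\Aut(F_{|J|})$.

The relators in Nielsen's presentation (see \cite[\S5.3]{DP}) have length at most an absolute constant $\ell_0\ge8$. We take as relators all words of length at most $\ell_0$ that are trivial in $G$. An \emph{almost action} is a finite set $X$ with a right action of the free group on $S$, and $B(X)$ is the set of points moved by some relator. We let $\dist(X,X')$ be $|X\triangle X'|$ plus the number of points of $X\cap X'$ at which some generator acts differently.

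Theorem \ref{thm:main} asserts that every almost action $X$ satisfies $\dist(X,Y)\le C_n|B(X)|$ for some finite $G$-set $Y$. One can always arrange $Y\supseteq X$ by adding fixed points.

We use two known results. The first is due to Kaluba, Kielak and Nowak, and is a uniform instance of Ozawa's criterion for property (T).

\begin{theorem}[\cite{KKN}]\label{thm:KKN}
There is $\lambda>0$ such that for all $m\ge7$ the unnormalized Laplacian $\Delta$ of $\SAut(F_m)$ with respect to the transvections satisfies $\Delta^2-\lambda\Delta=\sum_i\xi_i^*\xi_i$, where the $\xi_i\in\mathbb R[\SAut(F_m)]$ are supported in the ball of radius $2$.
\end{theorem}

\begin{theorem}[\cite{HV}]\label{thm:HV}
The spine of Auter space is contractible. Its vertices are the based graphs marked by a given free group, and its simplices are the chains of forest collapses.
\end{theorem}

\subsection*{Outline of the proof and of the paper}
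In \S\ref{sec:energy} we prove a spectral gap, valid in almost actions, for a family of subgroups of $G$. In \S\ref{sec:pieces} we use it to divide $X$ into \emph{pieces}, which replace the orbits of such a subgroup. In \S\ref{sec:merge} we show that two of these subgroups with small orbits generate a subgroup with small orbits. Consequently, if $G$ has large orbits then so does a subgroup supported on a small fraction of the letters.

In \S\ref{sec:clouds} we introduce \emph{clouds}, which record missing points. A cloud can be moved as long as many subgroups with disjoint supports have large orbits on it. In \S\ref{sec:paths} we show that paths in $G$, and discs filling them, can be chosen so that this remains true. This is where Auter space enters. In \S\ref{sec:proof} we assemble the new almost action.

\subsection*{Notations}
Suppose that Theorem \ref{thm:halve} fails for infinitely many $n$. Fix counterexamples $X=X_n$ and write $B=B(X)\neq\emptyset$. All objects below depend on $n$, and asymptotic statements refer to a fixed non-principal ultrafilter on these $n$. \emph{Bounded} means $O(1)$ and \emph{polynomial} means $n^{O(1)}$, with constants that are uniform in all other choices. A quantity is \emph{negligible} if it is at most $n^{-C}$ for every $C$. \emph{Almost surely} means outside an event of negligible probability. Put $s=(\log n)^2$.

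A \emph{weight} is a function $\beta:X\to[0,\infty)$ with $\|\beta\|_1\le n^{O(1)}|B|$. A sum of polynomially many weights is a weight, and so is the image of a weight under a doubly stochastic matrix. Words and matrices act on functions on the right. For doubly stochastic matrices on $X$ we write
\[
M\approx M'\quad\text{if}\quad\sum_{x,y}|M_{xy}-M'_{xy}|\le n^{O(1)}|B|.
\]
The \emph{error} of such a relation is the weight $\beta(x)=\sum_y|M_{xy}-M'_{xy}|$, so that $\|fM-fM'\|_1\le\ip{|f|,\beta}$. The relation $\approx$ is compatible with products and transposes.

An identity $u=v$ in $G$ is \emph{cheap} if it has polynomial length and polynomial area. It then fails at no more than $n^{O(1)}|B|$ points of $X$. Identities of bounded length are cheap, as is the commutation of two words of polynomial length with disjoint supports.

\section{Pools and ports}\label{sec:energy}

A \emph{pool} is a set $T$ of at least $\sqrt n/2$ letters. A \emph{port} is a letter $x\notin T$ together with one of the following three families of moves $(\gamma_z)_{z\in T}$: the \emph{slides} $z\mapsto zx$, the \emph{left insertions} $x\mapsto zx$, or the \emph{right insertions} $x\mapsto xz$. For a set of ports $\cT$, let $H(T,\cT)$ be the group generated by the generators of $G_T$ and the moves of these ports. It always comes with this generating set, closed under inverses. Note that $G_T=H(T,\emptyset)$.

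The move $\gamma_z$ commutes with $G_{T\setminus\{z\}}$. Moves $\gamma_z,\gamma'_{z'}$ of distinct ports with $z\ne z'$ commute, unless they are a slide and an insertion at the same letter. If a letter $x$ has a slide port and an insertion port, then three moves produce a signed transposition of $x$ with a letter of $T$. In that case every generator of $G_{T\cup\{x\}}$ is a bounded word in the generators of $H(T,\cT)$.

For $H=H(T,\cT)$ and $f\in\ell^2(X)$ let $\En_H(f)=\sum_r\|fr-f\|_2^2$, the sum being over the generators of $H$. An \emph{average in $H$} is a convex combination of words of polynomial length in these generators.

\begin{proposition}\label{prop:contract}
Enumerate the ports of $H=H(T,\cT)$ as $\tau_1,\dots,\tau_p$, with the insertions before the slides. There are averages $\Pi_0$ in $G_T$ and $\Pi_i$ in $H(T,\{\tau_i\})$ whose product $\Pi=\Pi_0\Pi_1\cdots\Pi_p$ has the following property. For every $C$ there is a weight $\beta$ such that
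\[
\En_H(f\Pi)\le n^{-C}\En_H(f)+\ip{f^2,\beta}\qquad\text{for all } f\in\ell^2(X).
\]
\end{proposition}

\begin{proof}
All vectors in this proof are images of $f$ under averages in $H$. Each generator moves such a vector by at most $n^{O(1)}\En_H(f)^{1/2}$. Write $b\sim b'$ if for every $C$ there is a weight $\beta$, independent of $f$, with $\|b-b'\|_2^2\le n^{-C}\En_H(f)+\ip{f^2,\beta}$. Polynomially many such estimates with uniform constants can be added. By Jensen's inequality, $bu\sim bv$ whenever $u=v$ is cheap. We call $b$ \emph{invariant} under a generator $r$ if $br\sim b$, and under a group if it is so under its generators.

\emph{Step 1. The pool.} Let $\Delta$ be the Laplacian of the transvections in $G_T$, acting on $\ell^2(X)$, and let $d$ be a polynomial bound for its norm. The coefficients of the identity element in Theorem \ref{thm:KKN} show that $\sum\|\xi_i\|_2^2$ is polynomial. So on $\ell^2(X)$ the two sides of that equation differ by a combination, of polynomial size, of operators $u-v$ with $u=v$ in $G$ and $|u|,|v|\le4$. Hence $\|b\Delta\|_2^2\ge\lambda\ip{b\Delta,b}-\ip{b^2,\beta}$ for a weight $\beta$. For $b'=b(1-\Delta/d)$ this gives
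\[
\ip{b'\Delta,b'}\le(1-\lambda/d)\ip{b\Delta,b}+\ip{b^2,\beta}.
\]
Let $\iota\in G_T$ be an inversion and put $\Pi_0=(1-\Delta/d)^{\lceil nd/\lambda\rceil}(1+\iota)/2$. Then $b\Pi_0$ is $G_T$-invariant for each of our vectors $b$.

\emph{Step 2. One port.} Fix a port with moves $\gamma_z$ and let $q=\lfloor n^{1/4}\rfloor$. We construct an average $A$ of products of distinct moves $\gamma_z$, using $O(q)$ letters $z$ in all, with this property: if $b$ is $G_T$-invariant then $bA$ is invariant under $G_T$ and under the moves of the port.

We use an elementary fact. If points $p_i$ in a Hilbert space have mutual distances within $\eta$ of $\delta$, then the means of any two subfamilies with at least $M$ members are at distance at most
\begin{equation}\label{eq:simplex}
\delta/\sqrt M+O(\sqrt{\delta\eta}+\eta).
\end{equation}
This follows from $\|\sum a_ip_i\|^2=-\frac12\sum a_ia_j\|p_i-p_j\|^2$ for $\sum a_i=0$. Order the letters of $T$, and for $\Lambda\subseteq T$ let $\gamma_\Lambda$ be the ordered product of the $\gamma_z$ with $z\in\Lambda$.

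Suppose that the port is an insertion. For $\Lambda\ne\Lambda'$ the element $\gamma_\Lambda\gamma_{\Lambda'}\ii$ inserts a word in which some letter occurs exactly once. It is therefore cheaply conjugate under $G_T$ to a single $\gamma_z$. Thus the vectors $b\gamma_\Lambda$ are equidistant, up to errors of the kind allowed in $\sim$. Let $A$ be the mean of $\gamma_\Lambda$ over the subsets of a fixed set of $q$ letters. By \eqref{eq:simplex}, $bA\gamma_z\sim bA$ for a letter $z$ coming after these, and $bA\sim bA'$ if $A'$ is built from any other $q$ letters. Every generator of $G_T$ commutes with some such $A'$, so $bA$ is as required.

Suppose that the port is a slide. Now the $\gamma_z$ commute, and for $\Lambda\neq\emptyset$ the element $\gamma_\Lambda$ is cheaply conjugate under $G_\Lambda$ to a single $\gamma_z$. Let $c$ be invariant under $G_{T'}$, take distinct letters $z,z_1,\dots,z_{200}\in T'$, and put $c_k=c\gamma_{z_1}\cdots\gamma_{z_k}$. In each of the families
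\[
\{c_k\}_{k\le100}\cup\{c_k\}_{k>100},\qquad\{c_k\}_{k\le100}\cup\{c_k\gamma_z\}_{k>100}
\]
all distances equal $\delta=\|c\gamma_z-c\|_2$, up to such an error $\eta$. By \eqref{eq:simplex}, $\gamma_z$ moves the mean of $\{c_k\}_{k>100}$ by at most $\delta/2+O(\eta)$. This mean is invariant under the group of the unused letters of $T'$. Let $A$ be the product of $q$ such averaging operators on disjoint sets of letters. Then $bA\gamma_z\sim bA$ for all unused $z$. If $A'$ is a copy of $A$ on unused letters then $bA\sim bAA'\sim bA'A\sim bA'$, and $G_T$-invariance follows as before.

\emph{Step 3. All ports.} If a letter has all three ports we ignore one of its insertions (taking $\Pi_i=1$), since its moves are bounded words in the other generators. At a letter with a slide and a right insertion we use the inverse slides $z\mapsto zx\ii$ in Step 2. Let $A_i$ be the average for $\tau_i$, chosen to avoid a fixed letter $z_0\in T$. Put $\Pi_i=A_i\Pi_0$ and $b_i=f\Pi_0\cdots\Pi_i$.

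Every $b_i$ is $G_T$-invariant by Step 1, with errors that do not grow with $i$. By Step 2, $b_i\sim b_{i-1}A_i$, and $b_i$ is invariant under the move $v=\gamma_{z_0}$ of $\tau_i$. We claim that this invariance persists, with an additive error at each later stage.

Let $u$ be a word occurring in $A_j$ with $j>i$. Either $u$ commutes with $v$, or $v$ is an insertion at a letter $x$ and $u$ slides a set of letters $\Lambda$ along $x^{\pm1}$. In the second case there is a cheap identity $uv=w\ii vu$, where $w\in G_T$ slides $\Lambda$ along $z_0^{\pm1}$. Since $b_{j-1}w\ii\sim b_{j-1}$, in both cases $\|b_{j-1}uv-b_{j-1}u\|_2$ exceeds $\|b_{j-1}v-b_{j-1}\|_2$ only by an allowed error. Hence $b_p=f\Pi$ is invariant under $H$.
\end{proof}

Consider the Schreier graph of $X$ with respect to the generators of $H$. Let $e(Y,Y')$ count the edges between disjoint sets, and put $|\partial Y|=e(Y,X\setminus Y)$.

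\begin{lemma}\label{lem:round}
There is a constant $c$ such that for every $C$ there is a weight $\beta$ with the following property. For each $Y\subseteq X$ there is $\theta\in[\frac13,\frac23]$ such that $Y'=\{1_Y\Pi>\theta\}$ satisfies
\[
|Y\triangle Y'|\le3\|1_Y\Pi-1_Y\|_1\le n^c|\partial Y|,\qquad|\partial Y'|\le n^{-C}|\partial Y|+\beta(Y).
\]
\end{lemma}

\begin{proof}
The first two inequalities hold for every $\theta$, since the words in $\Pi$ have polynomial length. An edge in the boundary of some $Y'$ is either in the boundary of $Y$ or has an endpoint where $|1_Y\Pi-1_Y|\ge\frac13$. There are $n^{O(1)}|\partial Y|$ such edges. By the Cauchy--Schwarz inequality the mean of $|\partial Y'|$ over $\theta$ is at most $n^{O(1)}(|\partial Y|\,\En_H(1_Y\Pi))^{1/2}$. Now apply Proposition \ref{prop:contract}.
\end{proof}

\section{From spectral gap to pieces}\label{sec:pieces}

\begin{proposition}\label{prop:pieces}
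For each $H=H(T,\cT)$ there is a partition of $X$ into \emph{$H$-pieces} with the following properties, where $\sE_H$ denotes averaging over the pieces.
\begin{enumerate}[label=(\alph*)]
\item At most $n^{O(1)}|B|$ edges, called \emph{cut edges}, join different pieces. In particular $r\sE_H\approx\sE_H\approx\sE_Hr$ for each generator $r$.
\item There is a weight $\beta$ with $\|f-f\sE_H\|_1\le n^{O(1)}\sum_r\|fr-f\|_1+\ip{|f|,\beta}$ for all $f$.
\item There is a lazy random walk in $H$ of polynomial length whose operator $\sW_H$ satisfies $\sW_H\approx\sW'_H$, where $\sW'_H$ preserves each piece and $\|\sW'_H-\sE_H\|_{2\to2}\le e^{-n}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\beta$ from Lemma \ref{lem:round} with $C=1$. We remove pieces one at a time. Let $F$ be the union of the pieces removed so far and let $F^c$ be its complement. The next piece is a non-empty set $P\subseteq F^c$ of least cardinality subject to
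\begin{equation}\label{eq:rule}
e(P,F^c\setminus P)\le\tfrac12e(P,F)+12\beta(P).
\end{equation}
The set $F^c$ itself satisfies this. Summing \eqref{eq:rule} over all pieces shows that there are at most $24\|\beta\|_1$ cut edges. This proves (a).

We claim that $|\partial Y|\ge|Y|/(4n^c)$ if $Y\subseteq P$ and $|Y|\le|P|/2$. Every non-empty $Y\subseteq F^c$ with $|Y|<|P|$ violates \eqref{eq:rule}, so
\[
0<|\partial Y|\le3e(Y,F^c\setminus Y)\quad\text{and}\quad\beta(Y)\le|\partial Y|/12.
\]
For such a set put $Y_1=Y'\cap F^c$. Then $|Y\triangle Y_1|\le n^c|\partial Y|$. If $0<|Y_1|<|P|$ then $|\partial Y_1|\le3|\partial Y'|\le|\partial Y|/2$. Iterate this, starting with a counterexample to the claim. Fewer than $|Y|/2$ points change in total, so all the sets are non-empty and smaller than $P$. Their boundaries are positive integers that are halved each time, which is absurd.

Let $\nu(x)$ be the number of cut edges at $x$. Delete the cut edges, and join any two points $x,x'$ of a piece $P$ by an edge of conductance $(\nu(x)+\nu(x'))/|P|$. By the claim, each piece now has Cheeger constant at least $1/(8n^c)$. Degrees remain polynomial, and the total conductance changed is $n^{O(1)}|B|$. The coarea formula gives (b), the new edges contributing $O(\ip{|f|,\nu+\nu\sE_H})$ to the total variation of $f$. Cheeger's inequality gives (c), with $\sW'_H$ the lazy walk on the modified graph.
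\end{proof}

A \emph{random word} in $H$ will always mean a sample of the walk in (c). The \emph{density} of a set $E$ in a piece $P$ is $|E\cap P|/|P|$. Write $K\prec H$ if each generator of $K$ is cheaply equal to a word in the generators of $H$.

\begin{lemma}\label{lem:calc}
Let $H,K,K'$ be groups of the above form.
\begin{enumerate}[label=(\alph*)]
\item If $K\prec H$ then $\sE_K\sE_H\approx\sE_H\approx\sE_H\sE_K$.
\item If $w\ii Kw\prec K'$ and $wK'w\ii\prec K$ then $\sE_Kw\approx w\sE_{K'}$.
\item If $r\ii Kr\prec K$ for every generator $r$ of $H$ then $\sE_H\sE_K\approx\sE_K\sE_H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:pieces}(b) to the rows of a doubly stochastic matrix $M$: if $Mr\approx M$ for all generators $r$ of $K$, then $M\sE_K\approx M$. Taking $M=\sE_H$ and transposing gives (a). In (b) we get $\sE_Kw\sE_{K'}\approx\sE_Kw$, and the transposed statement for $w\ii$ is $\sE_Kw\sE_{K'}\approx w\sE_{K'}$. In (c), part (b) gives $\sE_H\sE_Kr\approx\sE_H\sE_K$. Hence $\sE_H\sE_K\approx\sE_H\sE_K\sE_H$, which is symmetric.
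\end{proof}

\section{Merging small orbits}\label{sec:merge}

\begin{proposition}\label{prop:merge}
Let $|T|\ge n^{9/10}$. Let $\cT_1,\cT_2$ be disjoint sets of ports, each consisting only of slides or only of insertions. Put $H_i=H(T,\cT_i)$ and $H=H(T,\cT_1\cup\cT_2)$. There is a weight $\beta$ with the following property.

Let $s\le\kappa\le n^{1/10}$ and let $E\ne\emptyset$ be a set on which $\beta$ is negligible. Suppose that for $i=1,2$ the set $E$ lies in a union $Y_i$ of $H_i$-pieces with $|Y_i|\le e^\kappa|E|$. Then $E$ has density at least $e^{-5\kappa}$ in some $H$-piece.
\end{proposition}

Note that $\beta$ may be far larger than $e^{-\kappa}$ on $E$. For this reason we work in $\ell^1$ and use an entropy increment argument.

\begin{proof}
If $\cT_1$ and $\cT_2$ are of different types, we assume that $\cT_1$ consists of slides. For disjoint pools $T_1,T_2\subseteq T$ put $K_i=H(T_i,\cT_i)$, except that for different types we add to $K_1$ the slides along all letters of $T_2$. Then $K_i\prec H_i$, both groups increase with $(T_1,T_2)$, and $r\ii K_1r\prec K_1$ for the generators $r$ of $K_2$. Define
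\[
f=1_E\sE_{G_T},\qquad g(T_1,T_2)=f\sE_{K_2}\sE_{K_1}.
\]
The proof uses polynomially many relations $\approx$ and weights, none of which depends on $E$. We let $\beta$ be the sum of all their errors and of these weights, pulled back through the matrices previously applied to $1_E$. Each relation then yields an equality up to a negligible multiple of $|E|$ in $\ell^1$, which we denote by $\simeq$. A function is \emph{carried} by a set if it is $\simeq$ to its restriction to that set.

\emph{Step 1. The function $g=g(T_1,T_2)$ is carried by a set of size $e^{4\kappa}|E|$.} Put $\delta=e^{-2\kappa}$. The functions $f\sE_{K_i}$ and $f\sW_{K_i}$ are carried by $Y_i$, since applying $\sE_{H_i}$ to them gives $\simeq1_E\sE_{H_i}$. So Proposition \ref{prop:pieces}(c) and the Cauchy--Schwarz inequality on $Y_2$ show that $u=f\sW_{K_2}$ satisfies $u\simeq f\sE_{K_2}$. Also $u$ is carried by $\{u\ge\delta\}$, because $\delta|Y_2|\le e^{-\kappa}|E|$.

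For a random word $v$ in $K_2$ let $f_v=(fv)1_{\{u\ge\delta\}}$. Then $f_v\le u/\delta$, as $f\le1$. On average over $v$ we have $f_v\sE_{K_1}\simeq fv\sE_{K_1}\simeq f\sE_{K_1}v$ by Lemma \ref{lem:calc}(b). The last function is carried by $Y_1v$. Hence, on average, $f_v\sE_{K_1}$ is carried by the set where it is at least $\delta$. On that set $u\sE_{K_1}\ge\delta^2$. The mean of $f_v\sE_{K_1}$ is $\simeq g$, so $g$ is carried by $\{u\sE_{K_1}\ge\delta^2\}$. This set has at most $|E|/\delta^2$ points.

\emph{Step 2. Enlarging the pools eventually has little effect.} For $0\le h\le1$ put
\[
\Phi(h)=\sum_{x}\big((h(x)+\delta^3)\log(h(x)+\delta^3)-\delta^3\log\delta^3\big).
\]
This functional is convex and $O(\kappa)$-Lipschitz for the $\ell^1$ norm, and $\Phi(0)=0$. Let $\sE$ be averaging over any partition. Taylor's formula gives $\Phi(g)-\Phi(g\sE)\ge\sum(g-g\sE)^2/(4g)$, the sum being over the points where $g\ge\max(g\sE,\delta^3)$. By Step 1, $g$ is carried by $\{g\ge\delta^3\}$. Therefore
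\begin{equation}\label{eq:pinsker}
\|g-g\sE\|_1\le4\big(|E|(\Phi(g)-\Phi(g\sE))\big)^{1/2}+o(|E|).
\end{equation}

Let $k=\lfloor\sqrt n\rfloor$. For $1\le i\le n^{1/3}$ let $g_i=g(T_1,T_2)$, where $T_1$ and $T_2$ consist of the first and the last $ik$ letters of $T$. Since $|\Phi(g_i)|=O(\kappa|E|)$, there is an $i$ with $\Phi(g_i)-\Phi(g_{i+1})\le o(|E|)$. Fix it, put $g=g_i$, and let $Z$ consist of the $k$ letters following $T_1$.

By Lemma \ref{lem:calc}, enlarging $(T_1,T_2)$ amounts, up to $\simeq$, to applying the operators $\sE$ of the two enlarged groups in either order. This cannot increase $\Phi$. By Lemma \ref{lem:calc}(b), permuting the letters of $T$ changes $\Phi(g(T_1,T_2))$ negligibly, because $fw\simeq f$ for such a permutation $w$.

Let $L_1$ be the group $K_1$ for $(T_1\cup Z,T_2)$ and let $L_2$ be the group $K_2$ for $(T_1,T_2\cup Z)$. We conclude that $\Phi(g\sE_{L_j})\ge\Phi(g_{i+1})-o(|E|)$. So \eqref{eq:pinsker} gives
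\begin{equation}\label{eq:three}
\|g-g\sE_{L_j}\|_1=o(|E|)
\end{equation}
for $j=1,2$. It also holds for $L_3=G_{T\setminus(T_1\cup T_2)}$, whose generators fix $f$ up to $\simeq$ and commute with $K_1$ and $K_2$.

\emph{Step 3. Conclusion.} View $H$ as a group with pool $Z$, having the ports $\cT_1\cup\cT_2$ and all ports at the letters of $T\setminus Z$. The two generating sets of $H$ are bounded words in each other. Each port, together with $G_Z$, lies in one of $L_1,L_2,L_3$. We may therefore order the ports so that the operator $\Pi$ of Proposition \ref{prop:contract} is a product of at most six averages, each in a single $L_j$. For every set $Y$ this gives
\[
\|1_Y\Pi-1_Y\|_1\le4\sum_j\|1_Y-1_Y\sE_{L_j}\|_1+\beta'(Y)
\]
with a weight $\beta'$. Apply Lemma \ref{lem:round} with a large $C$, and then apply Proposition \ref{prop:pieces}(b) to $1_{Y'}\le3\cdot1_Y\Pi$. We obtain a weight $\beta''$ such that
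\begin{equation}\label{eq:angle}
\|h-h\sE_H\|_1\le O(1)\sum_j\|h-h\sE_{L_j}\|_1+\tfrac1n\|h\|_1+\ip{h,\beta''}
\end{equation}
for $h=1_Y$. Integrating over level sets extends \eqref{eq:angle} to all $h\ge0$. Indeed the level sets of $h\sE$ are unions of pieces, so $\int\|1_{\{h>\theta\}}-1_{\{h>\theta\}}\sE\|_1\,d\theta\le2\|h-h\sE\|_1$.

By \eqref{eq:three} and \eqref{eq:angle}, $g$ is within $o(|E|)$ of $g\sE_H\simeq1_E\sE_H$. So half of the mass of $1_E\sE_H$ lies on a set of size $e^{4\kappa}|E|$, and the proposition follows.
\end{proof}

\section{From pieces to clouds}\label{sec:clouds}

\subsection*{Blocks and gates}
Let $N$ be a large absolute constant, to be fixed in \S\ref{sec:proof}. Divide the letters into $N$ intervals, called \emph{blocks}, of size $m$ or $m+1$. The $i$-th \emph{lane} consists of the $i$-th letters of the blocks. A \emph{pair} is a union of two blocks.

A \emph{gate} is either a single generator or its inverse, or the word that performs the same such move on the same blocks in each of the lanes $1,\dots,m$, apart from some exceptional lanes. The \emph{complexity} of a word in gates is its length plus the number of its exceptional lanes. All gate words below have bounded complexity. If such a word is trivial in $G$ then it is cheaply so, as one sees by separating the lanes.

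A group $H(T,\cT)$ is \emph{standard} if $T$ and the sets of letters with each type of port are unions of boundedly many intervals. Once $N$ is fixed we use only finitely many combinatorial constructions, so we can fix bounds on complexity and on numbers of intervals that cover them all. There are then polynomially many gate words and standard groups.

Let $\varphi_0$ be the sum of the following weights:
\begin{itemize}
\item the indicators of $B$ and of the sets moved by trivial gate words;
\item for each standard $H$, the indicator of the endpoints of cut edges, and the error of $\sW_H\approx\sW'_H$;
\item the weights of Proposition \ref{prop:merge} for standard groups.
\end{itemize}
Let $M$ be the mean of the Markov operators of all gates and of all initial segments of the random words in standard groups. Put $\varphi=\sum_{j\ge0}2^{-j}M^j\varphi_0$. This is a weight with $M\varphi\le2\varphi$.

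Points at which $\varphi$ is negligible are called \emph{deep}. Gate words take deep points to deep points, and the path of a random word from a deep point is almost surely deep. In particular, suppose that the path of a word $u$ of polynomial length from $y$ is deep, and that $t$ is a random word in a standard group supported away from $u$. Then the whole grid spanned by $u$ and $t$ is almost surely deep, so
\begin{equation}\label{eq:grid}
yut=ytu\quad\text{almost surely.}
\end{equation}

\subsection*{Large and small orbits}
A \emph{test set} is a set $E$ with $n^{-O(1)}|B|\le|E|\le|B|$. To \emph{shrink} $E$ is to replace it by a subset that is again a test set. This preserves almost sure statements. A \emph{scale} $\sigma$ is one of $s,s^2,s^3$. A set is \emph{$\sigma$-moderate} if its size is at most $e^{O(\sigma)}|B|$.

Let $p(y,t)\in X$ be an almost surely deep random point, where $y$ is uniform in a test set, $t$ is an independent parameter, and $p$ is injective in $y$ for each $t$.

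\begin{definition}
A standard group $H$ is \emph{small} at $p$, at scale $\sigma$, if there are $\sigma$-moderate unions of $H$-pieces $Y_t$ with $p(y,t)\in Y_t$ almost surely. It is \emph{large} if $p(y,t)\notin Y_t$ almost surely for every such family.
\end{definition}

\begin{lemma}\label{lem:walk}
Let $h$ be an independent random word in $H$. The definition does not change if we allow arbitrary $\sigma$-moderate sets $Y_t$ and test $p(y,t)h$ in place of $p(y,t)$.
\end{lemma}

\begin{proof}
Almost surely $ph$ lies in the piece of $p$. Conversely, if $Y$ is moderate then so is the union $Y^+$ of the pieces in which $Y$ has density at least $e^{-\sigma}$. By Proposition \ref{prop:pieces}(c), the event that $p\notin Y^+$ and $ph\in Y$ has negligible probability.
\end{proof}

A random point is \emph{spread} if it almost surely avoids any given $s$-moderate set. Any cheap identity holds almost surely at a spread point, and any path of polynomial length from it is almost surely deep, provided that the words are independent of the point.

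\subsection*{Clouds}
For pairs $J,J',J''$, the symbols $t,t',t''$ denote independent random words in $G_J,G_{J'},G_{J''}$.

\begin{definition}
A \emph{cloud} $\bv$ over a test set $E$ is a collection of pairs, called its \emph{members}, ten of which are disjoint, together with a spread point $\psi_J(y,t)$ for each member $J$. We require that $\psi_J$ is injective in $y\in E$, and that for disjoint members
\begin{equation}\label{eq:coh}
\psi_J(y,t)\,t'=\psi_{J'}(y,t')\,t\quad\text{almost surely.}
\end{equation}
A word or a subgroup is \emph{accessible} if its support misses ten disjoint members.
\end{definition}

\begin{lemma}\label{lem:cloud}
Let $\bv$ be a cloud.
\begin{enumerate}[label=(\alph*)]
\item If an accessible standard group is large (small) at $\psi_J$ for one member $J$ missing its support, then it is so for all such members. We then call it large (small) at $\bv$. After shrinking, one of the two holds. The same is true of $G_{J''}$ for any pair $J''$.
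\item Members are large at scale $s$, and any pair that is large at scale $s$ can be added as a member.
\item Let $y\mapsto y'$ be an injection of $E$ into deep points. Suppose that for some member $J$ and each $y$ we have $\psi_J(y,t)=y't$ with probability at least $\frac12$. Then this holds almost surely for every member. We say that the points $y'$ \emph{represent} $\bv$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $J,J'$ be disjoint members missing the support of the random word $h$. Almost surely
\[
\psi_Jht'=\psi_Jt'h=\psi_{J'}th=\psi_{J'}ht.
\]
If $\psi_Jh\in Y_t$ almost surely for a single typical $t$, then $\psi_{J'}h\in Y_tt't\ii$ almost surely. So smallness passes from $J$ to $J'$. Conditioning on $t'$ shows the same for largeness. Overlapping members are compared through a third one. If the group is not large at $\psi_J$, then for some typical $t$ an $n^{-O(1)}$ fraction of the points $\psi_J(y,t)$ lie in a moderate union of pieces. Shrinking to these $y$ makes the group small at $\psi_{J'}$.

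(b) A member $J'$ is large by \eqref{eq:coh}. Let $J''$ be large, and let $J,J'$ be disjoint members missing it. Let $p$ be the common value in \eqref{eq:coh}. Almost surely $\psi_Jt''t'=pt''=\psi_{J'}t''t$, so
\[
\psi_Jt''t\ii=pt''(t')\ii t\ii,\qquad\psi_{J'}t''(t')\ii=pt''t\ii(t')\ii.
\]
Given typical $t$ and $t'$, the point $pt''$ is spread, since $J''$ is large. So the two expressions agree almost surely. It follows that $\psi_Jt''t\ii$ almost surely depends on neither $t$ nor $J$. Define $\psi_{J''}(y,t'')$ to be its value for a fixed typical $t$. It is spread, injective in $y$, and satisfies \eqref{eq:coh}.

(c) Let $J'$ be a member disjoint from $J$. For almost every $y$ choose a typical $t$ with $\psi_J(y,t)=y't$. Then $\psi_{J'}(y,t')=y'tt't\ii=y't'$ almost surely, by \eqref{eq:coh} and \eqref{eq:grid}. Repeat this to reach all members.
\end{proof}

We add all pairs that are large at scale $s$ as members, and we identify clouds that agree almost surely. By \eqref{eq:coh} a cloud is then determined by any single $\psi_J$. Its \emph{width} at scale $\sigma$ is the largest number of disjoint pairs that are large at this scale. We use the same terms for a test set of deep points, taking $p=y$. Such a set, if its width is at least $10$, represents a cloud $\psi_J=yt$. By \eqref{eq:grid}, an accessible group is large or small at the set exactly when it is so at the cloud.

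If $w$ is an accessible word of polynomial length, the points $\psi_Jw$, for $J$ missing its support, form a cloud $\bv w$. If deep points $y'$ represent $\bv$, and the paths of $w$ from them are deep or $w$ is a gate word, then the points $y'w$ represent $\bv w$. All these constructions follow deep paths. So if we start from a set of deep points $y$, then $\psi_J(y,t)$ almost surely stays in the $G$-piece of $y$.

From now on we shrink test sets without comment, so that each of the boundedly many groups under consideration is large or small. For a gate word $h$, saying that $hHh\ii$ is large or small at $\bv$ means that $H$ is so at $\bv h$.

\begin{lemma}\label{lem:rules}
The following hold at every scale, for accessible words and groups.
\begin{enumerate}[label=(R\arabic*)]
\item If $w$ is cheaply trivial then $\bv w=\bv$.
\item If $w$ is a word in the generators of $H$, or is supported away from $H$, then $H$ is large at $\bv w$ if and only if it is large at $\bv$.
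\item If $hHh\ii$ is small and the generators of $h'H'(h')\ii$ are bounded words in its generators, then $h'H'(h')\ii$ is small.
\item If $T$ is a block and $H(T,\cT_1)$ and $H(T,\cT_2)$ are small, then $H(T,\cT_1\cup\cT_2)$ is small.
\end{enumerate}
For test sets of deep points they hold for all gate words and standard groups.
\end{lemma}

\begin{proof}
(R1) holds because $\psi_J$ is spread. In (R2), either $w$ almost surely preserves the piece, or it commutes with the random word of Lemma \ref{lem:walk}. In (R3), let $u$ be a random word in $H'$. Applying the given identities one generator at a time shows that $\psi_Jh'u(h')\ii h$ is almost surely in the $H$-piece of $\psi_Jh$. For (R4), use (R3) to separate slides from insertions and to remove repeated ports. Then apply Proposition \ref{prop:merge} at most three times, to the deep points of $\psi_J(E,t)$ for a typical $t$. It shows that the generated group is not large. The proofs for deep points are the same.
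\end{proof}

In particular, if $G_J$ is large for an accessible union $J$ of at least two blocks, then $J$ contains a large pair. To see this, take one of its blocks as the pool in (R4).

\section{Paths of clouds}\label{sec:paths}

Let $k\ge12$. A gate word $a_1\cdots a_q$ is a \emph{path of width $k$} from $\bv$ if each of the clouds $\bv a_1\cdots a_i$, $0\le i\le q$, has width at least $k$. Each gate is then accessible when it is applied, though the whole word need not be.

A \emph{site} is a single letter, or the set of letters of a block in the lanes $1,\dots,m$ apart from some exceptional lanes. Moves between sites with the same lanes are performed in every lane. Let $x,u_1,\dots,u_{122}$ be sites in distinct blocks, either all single letters or all with the same lanes. We call the $u_j$ \emph{legs}. Fix gate words for the two automorphisms
\begin{align}
(x,u_1,\dots,u_{122})&\mapsto(x,\;u_1x,\;\dots,\;u_{122}x),\label{eq:f1}\\
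(x,u_1,\dots,u_{122})&\mapsto(u_{122}\ii x,\;u_1,\;u_1\ii u_2,\;\dots,\;u_{121}\ii u_{122}).\label{eq:f2}
\end{align}
A \emph{frame} is the empty word, or one of these words with no exceptional lanes. There are polynomially many frames. The goal of this section is to prove the next two statements.

\begin{proposition}\label{prop:close}
For every $L$ the following holds if $N$ is large enough. A path of width $30$ at scale $s$ that has complexity at most $L$ and is trivial in $G$ ends at its initial cloud, after shrinking.
\end{proposition}

\begin{proposition}\label{prop:exist}
For every $L_0$ there is $L_1$ such that the following holds for all large enough $N$, after shrinking. Let $\bv$ be a cloud of width at least $40$ at scale $s^2$ that has a large pair at scale $s^3$. Let $g$ be a gate word of complexity at most $L_0$. Then there are a frame $\alpha$ and a path from $\bv$, equal to $g\alpha$ in $G$, such that
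\begin{enumerate}[label=(\roman*)]
\item the path has complexity at most $L_1$ and width $38$ at scale $s^2$, and
\item its last cloud has width at least $45$ at scale $s^3$.
\end{enumerate}
The legs of $\alpha$ can be chosen outside any given $80$ blocks.

Likewise, if a test set $E$ of deep points has a large pair at scale $s^3$, then $E\alpha$ has width at least $45$ at that scale for some frame $\alpha$.
\end{proposition}

We start with an easy case.

\begin{lemma}\label{lem:classes}
Let the blocks be partitioned into classes, $k\ge12$ of which contain a pair that is large at $\bv$. A gate word each of whose gates stays within a class is a path of width $k$ from $\bv$. If it is trivial in $G$ then it ends at $\bv$.
\end{lemma}

\begin{proof}
The group of a class is accessible because of the other classes. By (R2) it stays large if it was large, and then the class still contains a large pair. Words supported in two classes are accessible as well. So by (R1) we may sort the gates according to their classes and cancel the word in each class.
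\end{proof}

\subsection*{The setting}
We work at scale $s$ for Proposition \ref{prop:close} and at scale $s^3$ for Proposition \ref{prop:exist}. Let $g$ be the given word and $\bv$ the initial cloud. If $45$ disjoint large pairs miss the support of $g$, both statements follow from (R1) and (R2). Assume otherwise.

Call a lane \emph{special} if it is lane $1$, lane $m+1$, an exceptional lane of $g$, or the lane of a letter in a single generator occurring in $g$. We use two \emph{kinds} of sites: the letters in special lanes, and the remaining parts of the blocks. Split each gate of $g$ into gates between sites of one kind. This lowers the width of a path by at most $2$, and by (R1) it does not change its end. Gates of different kinds commute. If $g$ is trivial then so is its part of each kind.

Set aside the blocks of $g$, the blocks of a maximal disjoint family of large pairs missing $g$, and any blocks we were asked to avoid. Also set aside the blocks of one large pair at $\bv$, and of disjoint large pairs witnessing the assumed widths ($28$ at each cloud of the path, or $40$ at scale $s^2$ at $\bv$). The remaining blocks are \emph{spare}. Every pair of spare blocks is small, and the number of blocks set aside does not depend on $N$.

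Fix a spare block $T$ as a pool. For a site $x$, let $P(x)$ be the group with pool $T$ and slides at the letters of $x$. Call $x$ \emph{loud} if $G_{T\cup x}$ is large. By (R4) there is a loud site $x_0$ at $\bv$, in a block that was set aside. Let $I$ consist of the sites of the same kind as $x_0$ in the blocks of $g$ and of $x_0$. We shall choose a set $V$ of legs, which are sites of this kind in distinct spare blocks (in lane $1$, if they are single letters). The size of $V$ will not depend on $N$.

We also reserve $60$ spare blocks $T'$ that are never moved. If a site outside them is loud, then by (R4) its block forms a large pair with each $T'$. So any $k\le60$ loud sites in distinct blocks give width $k$.

We now treat the sites in $I\cup V$ as free generators, and identify an ordered basis of $F_{I\cup V}$ with the element of $G$ that produces it in each lane. In a cloud obtained by applying this element, the slots carry the new basis elements. We use one of two models, according to whether $P(x)$ is large at $\bv$ for some $x\in I$.

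\subsection*{The slide model}
Suppose that some $P(x)$ is large. A \emph{position} is a basis consisting of a basis of $F_I$ in the slots $I$, and of an element $uw_u$ with $w_u\in F_I$ in each slot $u\in V$. A \emph{batch} is a basis of $F_I$ together with $122$ legs for each of its elements $x$. The elements $ux$, for the legs $u$ assigned to $x$, are its \emph{markers}, and for fixed $x$ they form a \emph{chain}.

Batches with disjoint sets of legs are \emph{compatible}. A position \emph{carries} a compatible family $\tau$ if all its markers stand in the slots of their legs. Any two positions carrying $\tau$ differ by a gate word that avoids the slots of the markers. We call such a word a \emph{$\tau$-step}.

\subsection*{The graph model}
Suppose that all $P(x)$ with $x\in I$ are small. Let $\mathcal G$ be the groupoid with objects $\{1\}\cup V$ whose arrows from $u$ to $v$ are the elements $u\ii wv$, $w\in F_I$. Its universal group is $F_{I\cup V}$. A \emph{position} is a free basis of $\mathcal G$, placed in the slots $I\cup V$. It is a connected graph with vertex set $\{1\}\cup V$ and fundamental group $F_I$. The initial basis is a rose at $1$ with one extra edge from $1$ to each leg.

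A \emph{batch} is a vertex $\Gamma$ of the spine for $F_I$, with the following data for each half-edge of $\Gamma$: legs $u_0,\dots,u_{60}$ placed in this order along it, in one of the two directions, and a lift of the half-edge to the universal cover. The \emph{markers} $u_{j-1}\ii u_j$ form a \emph{chain}. We assign this marker to the slot $u_j$. Batches with disjoint sets of legs are \emph{compatible} if their graphs span a simplex of the spine. We fix a linear order on the batches in use.

Let $\tau$ be a compatible family. On each half-edge of its largest graph, arrange the chains of the batches containing that half-edge according to the linear order, going away from the vertex. Replace each edge by the resulting path of markers, and call this graph $\Gamma_\tau$. Every leg of $\tau$ has a prescribed vertex in the universal cover $\widetilde\Gamma_\tau$.

A \emph{placement} assigns a vertex of $\widetilde\Gamma_\tau$ to every other leg. So placements are the vertices of a product of trees. A placement defines a functor from $\mathcal G$ onto the fundamental groupoid of $\Gamma_\tau$ which is an isomorphism on vertex groups. The arrows sent to trivial paths form a disjoint union of simply connected groupoids, the \emph{kernel}. A basis of the kernel is a forest, and together with the markers in their slots it is a position. We say that these positions \emph{carry} $\tau$.

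Suppose that the placements of several such positions differ only by moving legs across one or two given markers. After collapsing these markers they define the same functor. So in all these positions the elements other than the remaining markers generate the same subgroup. The positions therefore differ by gate words that avoid the slots of the remaining markers. A \emph{$\tau$-step} is such a word between positions with equal or adjacent placements, avoiding all markers except the one crossed.

\begin{lemma}\label{lem:steps}
In both models:
\begin{enumerate}[label=(\alph*)]
\item Positions carrying a compatible family $\tau$ exist, and any two are joined by $\tau$-steps.
\item If $\emptyset\ne\tau'\subseteq\tau$, then these positions carry $\tau'$, and $\tau$-steps are $\tau'$-steps.
\item Every loop of $\tau$-steps is, up to backtracking, a product of conjugates of loops of $\tau$-steps that each involve at most two marker slots.
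\end{enumerate}
\end{lemma}

\begin{proof}
This is clear in the slide model. In the graph model, (b) follows by collapsing the markers that are not in $\tau'$. Parts (a) and (c) hold because a product of trees is connected and its $2$-skeleton, which consists of squares, is simply connected.
\end{proof}

\subsection*{Markers are loud}
Consider the following condition $(*)$ on a cloud together with a position. Here $P_u$ and $Q_u$ denote the groups with pool $T$ given by slides and by right insertions at the \emph{original} generator $u\in V$, expressed in the current basis.
\begin{itemize}
\item In the slide model: $P(x)$ is large for some slot $x\in I$, and all $P_u$ are small.
\item In the graph model: $P(e)$ is small for every edge $e$, all $Q_u$ are small, and some edge is loud.
\end{itemize}
The group $P_u$ is the conjugate of a standard group by the word removing $w_u$. In the graph model our positions have no loops at legs. If the edges $e,e_1,\dots,e_k$ at $u$ are directed towards $u$, then $Q_u$ inserts a letter on the right of all of them at once. So in the basis
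\begin{equation}\label{eq:star}
e,\;e_1e\ii,\;\dots,\;e_ke\ii
\end{equation}
it is the standard group of right insertions at $e$. Condition $(*)$ holds at $\bv$ with the initial basis, since pairs of spare blocks are small.

\begin{lemma}\label{lem:loud}
Assume that the words and groups in the following proof are accessible. Then $(*)$ is preserved by a word between two positions, and by gates of the other kind. If $(*)$ holds at a position carrying a batch, then all markers of some chain of this batch are loud.
\end{lemma}

\begin{proof}
Let the word involve the slots $A$. The groups $P_u,Q_u$ are only rewritten, so they stay small by (R3). Slots outside $A$ are covered by (R2). The word normalizes $G_{T\cup A}$ and the group of slides along $A$. In the slide model it also normalizes the group of slides along $A\cap I$. By (R3) and (R4), each of these groups is small exactly when the corresponding groups of all its slots are small. So $(*)$ is preserved. Gates of the other kind are covered by (R2).

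In the slide model, change the slots $I$ to the basis of the batch. Then $P(x)$ is large for one of its elements $x$. Let $u$ be a leg of $x$. If slides along $ux$ were small, then (R4) in the basis $(ux,u)$ would make slides along $x$ small. So the marker $ux$ is loud.

In the graph model, suppose that $e$ is the only loud edge at a leg $u$. In the basis \eqref{eq:star} all slides are small. Left insertions at $e_ie\ii$ are left insertions at $e_i$ in the old basis, so they are small. Right insertions at $e$ form $Q_u$. By (R4) the whole group on $T$ and these edges is small, a contradiction.

Thus the loud edges form a non-empty graph with at most one leaf, namely $1$. So they contain an embedded cycle. The edges that are not markers of the batch form a forest. Collapsing them sends the cycle to a non-constant closed path using no edge twice, and such a path runs through an entire chain.
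\end{proof}

We use Lemma \ref{lem:loud} in two situations, and accessibility holds in both.

First, suppose that a batch in $\tau$ already has a loud chain, and that we take a $\tau$-step. The step involves at most one marker of the chain, and at most two markers of the chain meet any leg. The other markers, with the reserved blocks, make everything accessible. So \emph{every sequence of $\tau$-steps is then a path of width $58$, along which $(*)$ holds and every batch of $\tau$ has a loud chain.}

Second, we may \emph{attach a batch} to a basis of $F_I$ by applying \eqref{eq:f1} in the slide model, or \eqref{eq:f2} in the graph model, to each slot of $I$ in turn with new legs. The resulting position carries a batch. In the graph model its graph is the rose of that basis. To see that this is a path, take a witnessing family of disjoint large pairs, make each of them a class, and put each leg in the class of its site. Then Lemma \ref{lem:classes} applies. Each word or group needed for Lemma \ref{lem:loud} involves only $T$ and one class, so it is accessible.

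\begin{proof}[Proof of Proposition \ref{prop:exist}]
Attach a batch to the initial basis. By Lemma \ref{lem:classes} this is a path of width $40$ at scale $s^2$. By Lemma \ref{lem:loud} it ends with a chain that is loud at scale $s^3$.

Choose a batch, with new legs, for each basis of $F_I$ along $g$. In the graph model, two roses differing by a transvection are collapses of one graph, a theta graph wedged with the other petals. Insert a batch for this graph between them. Consecutive batches are compatible. By Lemma \ref{lem:steps} we can pass along them by steps, performing the gates of the other kind as they occur. We finish at the position obtained by attaching the last batch after $g$. The complexity so far is bounded in terms of $L_0$ alone.

Some site $x\in I$ now has a loud chain. Undo the attaching words of the other sites. If $x$ is not a single letter, apply its attaching word also in the special lanes up to $m$. By (R2) the markers of the chain stay loud. The total is $g\alpha$ for a frame $\alpha$.

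For a set of deep points there is no accessibility condition. If its width is less than $45$, take $g$ empty and $I=\{x_0\}$ and argue in the same way.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:close}]
Let $g=a_1\cdots a_q$ and $\bv_i=\bv a_1\cdots a_i$. Choose batches along $g$ as in the previous proof, the last being equal to the first. Let $\alpha_i$ be the word attaching the batch of the $i$-th basis, so $\alpha_q=\alpha_0$.

\emph{Step 1. Lifting the loop.} We join the positions after $\alpha_{i-1}$ and after $\alpha_i$ by a sequence of steps $w_i$, including the gate $a_i$ itself if it is of the other kind. Split $F_I$ into free factors: one for the sites of $a_i$ in $I$, and one for each other site. The batches split accordingly, if we choose lifts within these factors. We construct $w_i$ by applying Lemma \ref{lem:steps} to each factor separately, with its own legs.

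Form classes from $28$ disjoint large pairs at $\bv_{i-1}$, merge the classes met by $a_i$, and put each leg in the class of its factor. Lemma \ref{lem:classes} gives
\[
\bv_{i-1}\alpha_{i-1}w_i=\bv_i\alpha_i.
\]
So it is enough to show that $w=w_1\cdots w_q$ takes $\bv\alpha_0$ to itself. The gates of the other kind avoid the blocks of all markers and commute with all steps. By (R1) we can move them to the end and cancel them.

\emph{Step 2. Filling the loop.} The batches form a cyclic sequence in which neighbours are compatible. It bounds a triangulated disc with a batch at each vertex, such that the batches of each simplex are compatible. In the slide model this is clear. In the graph model, fill the corresponding loop in the spine by Theorem \ref{thm:HV}, and give every interior vertex a batch with new legs. (A very short cyclic sequence is first lengthened by repeating bases with new legs.) Up to relabelling there are finitely many loops of complexity at most $L$. So the number of legs is bounded in terms of $L$, and there are enough spare blocks if $N$ is large.

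For each simplex $\tau$ of the disc choose a position carrying it. For each inclusion $\tau'\subset\tau$ join the two positions by $\tau'$-steps. On the boundary use the choices made in $w$. A triangle of the barycentric subdivision contains a vertex $p$ of the disc, and by Lemma \ref{lem:steps}(b) its boundary is a loop of $\{p\}$-steps.

By Lemma \ref{lem:steps}(c), $w$ is therefore a product of conjugates of loops, each of which stays among positions carrying one batch and involves at most two of its markers. All the conjugating words are paths along which $(*)$ holds, by Lemma \ref{lem:loud}. So that batch has a loud chain, and each of these loops is an accessible trivial word. It fixes the cloud by (R1).
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Let $L_1$ be given by Proposition \ref{prop:exist} for words of the form $\alpha\ii r\alpha'$, where $\alpha,\alpha'$ are frames and $r\in S^{\pm1}\cup\{1\}$. Let $L_2$ be $L_1$ plus the largest complexity of a frame. Fix $N$ large enough for Proposition \ref{prop:exist}, and for Proposition \ref{prop:close} with $L=10\ell_0L_2$.

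Let $O=\{\varphi>e^{-s}\}$. This set is $s$-moderate, and it contains $B$ and the endpoints of all cut edges. Let $D$ be the union of the $G$-pieces in which $O$ has density greater than $e^{-s^5}$. Put $U=X\setminus(O\cup D)$. Then
\begin{equation}\label{eq:size}
|X\setminus U|\le e^{2s^5}|B|.
\end{equation}
The points of $U$ are deep. A path starting in $U$ can leave it only by entering $O$ within the same $G$-piece.

\subsection*{Nodes}
For each pair $J$ fix $n$ independent samples $\omega$ of the random word in $G_J$. One condition on this choice is imposed in the proof of Lemma \ref{lem:total}. For a frame $\alpha$ and a sample $\omega$, let $R_{\alpha,\omega}$ be the set of $y\in U$ from which the path of $\omega\ii\alpha\ii$ leaves $U$. Let $R$ be the union of these sets. It is $s$-moderate, and its density in each $G$-piece is at most $n^{O(1)}e^{-s^5}$.

The points of $U$ are called \emph{old nodes}. A \emph{new node} is a triple $(y,\alpha,\omega)$ with $y\in R_{\alpha,\omega}$, for which there are $40$ disjoint pairs $J'$, missing the pair of $\omega$, such that $R$ has density at most $e^{-s^3}$ in the $G_{J'}$-piece of $y$. We fix such pairs for each new node. The node stands for the point that $y\omega\ii\alpha\ii$ ought to be.

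A \emph{family} is a test set of old nodes, or a test set of new nodes with the same $\alpha$, $\omega$ and pairs. The \emph{state} of an old family is its set of points, and its frame is empty. The points $y$ of a new family represent a cloud of width at least $40$ at scale $s^2$. Applying $\omega\ii$ gives another such cloud, which is the state of the family.

This state has a large pair at scale $s^3$. Indeed $G$ is large at the points $y$ at this scale, by the density bound on $R$. So some pair $J'$ is large there by (R4). If $J$ is the pair of $\omega$ then $G_{J\cup J'}$ is large, and it remains so after $\omega\ii$ by (R2). Thus Proposition \ref{prop:exist} applies to the state of every new family.

Consider two families indexed by the same set, with frames $\alpha$ and $\alpha'$, and let $g\in G$. They are \emph{$g$-linked} if one of the following holds:
\begin{itemize}
\item their states are clouds, joined by a path of width $30$ at scale $s$ that equals $\alpha\ii g\alpha'$ in $G$;
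\item their states are, or are represented by, deep points that differ by a gate word equal to $\alpha\ii g\alpha'$ in $G$.
\end{itemize}
If one cloud on a path is represented by deep points then so are all the others. Hence links can be reversed and composed.

\subsection*{Arrows}
Links refer to test sets and are asymptotic notions. We now define a relation between individual nodes that detects them. Let $r\in S^{\pm1}\cup\{1\}$. We draw an \emph{$r$-arrow} in the following cases.
\begin{enumerate}
\item From an old node $x$ to the old node $xr$, if $xr\in U$.
\item From $(y,\alpha,\omega)$ to an old node $x$, if $yt\omega\ii=xr\ii\alpha t$ with probability greater than $\frac12$, for the random word $t$ of one of the pairs of the node.
\item From $(y,\alpha,\omega)$ to $(y',\alpha',\omega')$, if there is a route that succeeds, in the following sense.
\end{enumerate}
A \emph{route} consists of a gate word $a_1\cdots a_q=\alpha\ii r\alpha'$ of complexity at most $L_2$, pairs $J_0,\dots,J_{q+1}$, and lists $\mathcal J_0,\dots,\mathcal J_q$. Put $a_0=\omega\ii$ and $a_{q+1}=\omega'$. We require that $J_0$ is a pair of the first node, that $J_i$ misses the blocks of $a_i$, and that $\mathcal J_i$ consists of $30$ disjoint pairs missing $J_i$, one of which is $J_{i+1}$. For independent random words $t_i$ in $G_{J_i}$ put
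\[
w_i=t_0a_0\cdot t_1t_0\ii a_1\cdots t_it_{i-1}\ii a_i.
\]
The route \emph{succeeds} if the following both hold with probability greater than $\frac12$:
\begin{itemize}
\item $yw_{q+1}=y't_{q+1}$;
\item for all $i\le q$ and $J\in\mathcal J_i$, the set $Rw_i$ has density at most $e^{-s^2}$ in the $G_J$-piece of $yw_i$.
\end{itemize}

Finally, the reverse of an $r$-arrow is declared to be an $r\ii$-arrow. There are polynomially many routes, and each defines a partial injection. So every node meets polynomially many arrows.

\begin{lemma}\label{lem:arrows}
The following hold after shrinking. Two families whose corresponding nodes are joined by $r$-arrows are $r$-linked, with complexity at most $L_2$. Conversely, if two families are $r$-linked with complexity at most $5\ell_0L_2$, then corresponding nodes are joined by $r$-arrows.
\end{lemma}

\begin{proof}
For two old families both statements are clear. For a new family and an old family they follow from Lemma \ref{lem:cloud}(c). Consider two new families with states $\bv,\bv'$.

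Given arrows, shrink so that they have the same direction and route. We show by induction that $\bv a_1\cdots a_i$ has the member $J_i$, with $\psi_{J_i}(y,t_i)=yw_i$ almost surely. Assume this for $i$. If a pair in $\mathcal J_i$ were small at scale $s$, then $Rw_i$ would almost surely have density $e^{-O(s)}$ in the piece of $yw_i$, and the route would not succeed. So these pairs are large. Then \eqref{eq:coh} gives the assertion for $i+1$. Thus $a_1\cdots a_q$ is a path of width $30$. By Lemma \ref{lem:cloud}(c) the points $y'$ represent $\bv a_1\cdots a_q\omega'$, so the path ends at $\bv'$.

Conversely, let the families be linked. Proposition \ref{prop:exist} gives a path from $\bv$ equal to $\alpha\ii r\alpha'\alpha''$, where the legs of the frame $\alpha''$ avoid the $40$ pairs of the second family. Then $\alpha''$ is a path of width $39$ from $\bv'$ at scale $s^2$. The two paths have the same end. This follows from Proposition \ref{prop:close}, or directly if the states are represented by deep points.

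So $\bv$ is joined to $\bv'$ by a path of complexity at most $L_2$ and width $38$ at scale $s^2$. Choose the pairs and lists of a route among its large pairs, taking for $J_{q+1}$ a pair of the second family. The pieces in which $Rw_i$ has density greater than $e^{-s^2}$ form an $s^2$-moderate set, which $yw_i$ almost surely avoids. Hence the route succeeds for all but a negligible fraction of the nodes.
\end{proof}

Call a set of nodes \emph{thin} if its size is a negligible multiple of $|B|$. A set of nodes that is not thin contains a family.

\begin{lemma}\label{lem:total}
For a suitable choice of the samples and every $r\in S^{\pm1}\cup\{1\}$, the nodes with no outgoing $r$-arrow form a thin set.
\end{lemma}

\begin{proof}
We first choose the samples. Fix $\alpha,\omega$, a point $y\in R_{\alpha,\omega}$, a pair $J$, and the gates and pairs of a route. Say that a word $\omega'$ in $G_J$ \emph{lands} if, with $a_{q+1}=\omega'$, the point $yw_{q+1}t_{q+1}\ii$ takes a single value in $U$ with probability greater than $\frac12$. For $x\in U$ with $xr\in O$, a frame $\alpha'$ and a pair $J_0$, define landing in the same way using $xr\alpha't_0\omega't_0\ii$.

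This notion depends on no sample other than $\omega$. If a random word lands with probability at least $\frac12$, then the probability that none of the samples lands is at most $2^{1-n}$. There are at most $e^{O(s)}|B|$ sets of data. So we can fix the samples so that this failure occurs only for a thin set of nodes.

Suppose that the lemma fails. Take a family of nodes without outgoing $r$-arrows, outside this thin set. If the family is new, Proposition \ref{prop:exist} gives a path from its state, equal to $\alpha\ii r\alpha'$, to a cloud $\bv'$ of width at least $45$ at scale $s^3$. If it is old then the points $xr$ are deep and lie in $O\setminus D$. So $G$ is large at them at scale $s^3$, and for some frame $\alpha'$ the points $xr\alpha'$ represent such a cloud $\bv'$.

Let $J$ be one of the $45$ large pairs of $\bv'$, and let the last pair of the route be another. The point $\psi_J(y,t)$ is spread and stays in its original $G$-piece, so it almost surely lies in $U$. By \eqref{eq:coh}, a random word in $G_J$ almost surely lands. After shrinking, a single sample $\omega'$ lands for the whole family, at points $y'\in U$. These represent $\bv'\omega'$ by Lemma \ref{lem:cloud}(c).

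Shrink so that all or none of the $y'$ lie in $R_{\alpha',\omega'}$. In the first case almost all $(y',\alpha',\omega')$ are new nodes, since the other $44$ pairs are large at the points $y'$ at scale $s^3$. The state of this family is $\bv'$. In the second case the points $x'=y'(\omega')\ii(\alpha')\ii$ are old nodes, and the points $x'\alpha'$ represent $\bv'$ by \eqref{eq:grid}. In both cases we have an $r$-link. Lemma \ref{lem:arrows} turns it into $r$-arrows, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:halve}]
Consider chains of at most $2\ell_0+2$ arrows, at most $\ell_0$ of which have a label other than $1$. Suppose that the product of the labels is $1$ in $G$, or that only one label is non-trivial. Call the product $r$. We claim that, outside a thin set of initial nodes, the two ends of such a chain are joined by an $r$-arrow.

Otherwise there is a family of counterexamples, all using the same types of arrows and the same routes. By Lemma \ref{lem:arrows} consecutive families are linked. Composing the links and applying the lemma again gives the missing arrows. This proves the claim, including the case of the empty chain.

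Discard the exceptions to this claim and to Lemma \ref{lem:total}. On the remaining nodes the $1$-arrows form an equivalence relation. Let $X'$ be the set of classes. Distinct old nodes lie in distinct classes, since the only arrows between old nodes are of type (1). By the claim, the $r$-arrows induce a partial injection of $X'$ whose inverse is induced by the $r\ii$-arrows, and these maps satisfy every relator wherever it can be evaluated. Each of them is undefined only on a thin set, because nodes meet polynomially many arrows.

Extend these maps to permutations of $X'$. The resulting almost action has $|B(X')|=o(|B|)$. Identify old nodes with their classes. Then $X'$ contains $U$ apart from a thin set, and the old action is kept on edges between the retained points. There are at most $e^{O(s)}|B|$ new nodes. So \eqref{eq:size} gives $\dist(X,X')\le e^{3s^5}|B|\le e^n|B|$. This contradicts the choice of $X$.
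\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:halve} repeatedly. Since $|B|$ is an integer, after finitely many steps we reach a finite $G$-set $Y$. Summing the geometric series gives $\dist(X,Y)\le2e^n|B(X)|$.
\end{proof}

\section{Quotients}

\begin{proof}[Proof of Corollary \ref{cor:quot}]
Let $K\lhd G$ be generated by the words $k_1,\dots,k_p$, and present $G/K$ by adding them as relators. Let $X$ be an almost action of $G/K$ in which relators fail at $b$ points. By Theorem \ref{thm:main} there is a $G$-set $Y$ at distance $O(b)$ from $X$, where constants now depend on $n$ and on the $k_i$. Each $k_i$ moves $O(b)$ points of $Y$. So the fixed set of $K$ omits $O(b)$ points. It is $G$-invariant because $K$ is normal, and it is the required $G/K$-set.

The kernels for $\Out(F_n)$ and $\mathrm{GL}_n(\bbZ)$ are $F_n$ and $\mathrm{IA}_n$. The latter is finitely generated by a theorem of Magnus.
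\end{proof}

Large rank is used in the entropy argument of \S\ref{sec:merge} and for the supply of spare blocks in \S\ref{sec:paths}. This leaves the following open.

\begin{question}
What is the least $n_0$ such that $\Aut(F_n)$ is flexibly P-stable for all $n\ge n_0$? Are mapping class groups of closed surfaces of large genus flexibly P-stable?
\end{question}

\begin{thebibliography}{99}

\bibitem{BC} O.~Becker and M.~Chapman, \emph{Stability of approximate group actions: uniform and probabilistic}, J. Eur. Math. Soc. \textbf{25} (2023).

\bibitem{BL} O.~Becker and A.~Lubotzky, \emph{Group stability and Property (T)}, J. Funct. Anal. \textbf{278} (2020).

\bibitem{DP} M.~B.~Day and A.~Putman, \emph{A Birman exact sequence for the Torelli subgroup of $\Aut(F_n)$}, arXiv:1507.08976.

\bibitem{DGLT} M.~De Chiffre, L.~Glebsky, A.~Lubotzky and A.~Thom, \emph{Stability, cohomology vanishing, and nonapproximable groups}, Forum Math. Sigma \textbf{8} (2020).

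\bibitem{FSS} F.~Fournier-Facio, R.~Sauer and E.~Schesler, \emph{Higher Brin--Thompson groups are Kazhdan}, arXiv:2610.09524.

\bibitem{HV} A.~Hatcher and K.~Vogtmann, \emph{Cerf theory for graphs}, J. London Math. Soc. \textbf{58} (1998).

\bibitem{Ioana} A.~Ioana, \emph{Stability for product groups and property $(\tau)$}, J. Funct. Anal. \textbf{279} (2020).

\bibitem{KKN} M.~Kaluba, D.~Kielak and P.~W.~Nowak, \emph{On property (T) for $\Aut(F_n)$ and $\mathrm{SL}_n(\bbZ)$}, Ann. of Math. \textbf{193} (2021).

\bibitem{Kun} G.~Kun, \emph{On sofic approximations of property (T) groups}, arXiv:1606.04471.

\bibitem{KT} G.~Kun and A.~Thom, \emph{Inapproximability of actions and Kazhdan's property (T)}, arXiv:1901.03963.

\bibitem{LL} N.~Lazarovich and A.~Levit, \emph{Virtually free groups are stable in permutations}, arXiv:2103.05583.

\bibitem{LLM} N.~Lazarovich, A.~Levit and Y.~Minsky, \emph{Surface groups are flexibly stable}, arXiv:1901.07182.

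\bibitem{Thom} A.~Thom, \emph{Permutation stability of the integral special linear group and applications}, arXiv:2612.24298.

\end{thebibliography}

\end{document}
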